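# Orthogonal periods of cusp forms on the general linear group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a cuspidal representation of $\mathrm{GL}_n$ over a number field has a non-zero period over some orthogonal group if and only if all its local components satisfy the parity condition that describes the image of the metaplectic correspondence. This is the criterion predicted by Jacquet. We also determine the support of the Plancherel measure for the space of quadratic forms over any $p$-adic field.

**Contents.** 1. Introduction. 2. An identity of invariant functionals. 3. Proof of Proposition 2.4. 4. Completion of proof.

## 1. Introduction

### 1.1

This paper determines which cuspidal automorphic representations of $\mathrm{GL}_n$ have a non-zero period over an orthogonal group.

Jacquet conjectured that they are the lifts from the metaplectic double cover of $\mathrm{GL}_n$ [J2]. The case $n=2$ is closely tied to the work of Waldspurger and was treated in [J1]. For larger $n$ Jacquet proposed a comparison of relative trace formulas. Its fundamental lemma is due to Mao for $n=3$ [M], and to Do for all $n$ in large residual characteristic [D]. Offen proved an inversion formula for the orbital integrals involved [O]. To our knowledge, the existence of a non-zero period has remained open for every $n\ge3$.

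The local problem has been solved for supercuspidal representations in odd residual characteristic by Zou [Zo], following Hakim–Lansky and Hakim in the tame case [HL, H]. The Steinberg representation was studied by Wang and Zou [WZ].

We use neither trace formulas nor types. Our starting point is the work of Lapid and Offen on the space of symplectic forms [LO].

### 1.2

We begin with some local definitions. Let $F$ be a local field of characteristic $0$, let $G_n=\mathrm{GL}_n(F)$ and let $\nu=|\det|$. Denote by $X_n$ the set of invertible symmetric $n\times n$ matrices. For $S\in X_n$ let $O_S=\{h:{}^thSh=S\}$.

We call a representation of $G_n$ *almost tempered* if it has the form
$$\pi=\delta_1\nu^{s_1}\times\dots\times\delta_k\nu^{s_k},\qquad -\tfrac12<s_i<\tfrac12,$$
where the $\delta_i$ are unitary and square-integrable and $\times$ is normalized parabolic induction. Such a representation is irreducible and generic, and it determines the factors up to order. The local components of a unitary cuspidal representation are almost tempered.

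We call $\pi$ *even* if $\delta_i(-I)=1$ for every $i$. For $S\in X_n$ consider the linear form on $\pi\otimes\tilde\pi$ given by
$$\alpha_S(x\otimes\tilde x)=\int_{O_S}\langle\pi(h)x,\tilde x\rangle\,dh .$$
The integral converges absolutely (Lemma 2.1).

**Theorem 1.2.** *Let $F$ be a number field and $\pi$ an irreducible unitary cuspidal representation of $\mathrm{GL}_n(\mathbb A)$. The following are equivalent.*

1. *There is $S\in X_n(F)$ such that the period $\mathcal P_S(\varphi)=\int_{O_S(F)\backslash O_S(\mathbb A)}\varphi(h)\,dh$ is not identically zero on $\pi$.*
2. *The representation $\pi_v$ is even for every place $v$.*

*Suppose that they hold. Let $\Sigma$ be a finite set of places, and for $v\in\Sigma$ let $S_v\in X_n(F_v)$ be such that $\alpha_{S_v}\ne0$ for $\pi_v$. Then $S$ can be chosen congruent to $S_v$ over $F_v$ for all $v\in\Sigma$.*

At a finite place where $\pi_v$ is unramified, every $S_v$ is allowed, by Lemma 2.2. Thus infinitely many classes of forms $S$ have a non-zero period.

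Evenness is the condition, called *metic* by Flicker and Kazhdan, that describes the image of the local metaplectic correspondence [FK]. In particular, a cuspidal representation all of whose local components are lifts has a non-zero orthogonal period. That the everywhere even cuspidal representations are exactly the global lifts is known for $n=2$ [F], and under auxiliary hypotheses for all $n$ [FK]. In those cases Theorem 1.2 gives Jacquet's conjecture in its original wording. We prove no new cases of the global correspondence itself, and our arguments do not use it.

### 1.3

The local counterpart of Theorem 1.2 holds in every residual characteristic.

**Theorem 1.3.** *Let $F$ be a local field of characteristic $0$ and $\pi$ an almost tempered representation of $G_n$. The following are equivalent.*

1. *$\pi$ has a non-zero $O_S$-invariant linear form for some $S\in X_n$.*
2. *$\alpha_S\ne0$ for some $S\in X_n$.*
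3. *$\pi$ is even.*

**Corollary 1.3.** *Let $F$ be $p$-adic and let $\mu_{\mathrm{pl}}$ be the Plancherel measure of $G_n$. Then*
$$L^2(X_n)\simeq\int_{\pi\text{ tempered and even}}\pi^{\oplus m(\pi)}\,d\mu_{\mathrm{pl}}(\pi),\qquad 1\le m(\pi)<\infty .$$
*In particular, a square-integrable representation is relatively discrete for $X_n$ if and only if its central character is trivial on $-1$.*

Here $m(\pi)$ is the sum of the ranks of the forms $\alpha_S$, over the congruence classes of $S$. We do not compute it.

### 1.4

Lapid and Offen work with the representations $\pi\nu^{s}\times\pi\nu^{-s}$ of $\mathrm{GL}_{2n}$. At $s=\frac12$ the closed orbit of $\mathrm{Sp}_{2n}$ on the Grassmannian carries an invariant functional. They compare it with the standard intertwining operator by merging an integral over $U\cap\mathrm{Sp}_{2n}$ with one over the rest of the unipotent radical $U$.

We carry this out for the split orthogonal group $O_{2n}$. The closed orbit functional $Z$ now lives at $s=-\frac12$, and the rest of $U$ is the space of symmetric matrices. As a result, the composition of $Z$ with the intertwining operator unfolds to the forms $\alpha_S$ (Proposition 2.5).

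The functional $Z$ is then used twice. Locally, if all the $\alpha_S$ vanished for an even square-integrable representation, then $Z$ would force a certain non-negative integral to be negative. Globally, if all the periods $\mathcal P_S$ vanished, then $Z$ would give a double pole to the period of a truncated Eisenstein series that has only a simple pole.

Computing periods of truncated Eisenstein series orbit by orbit goes back to Jacquet–Rallis [JR] and Jacquet–Lapid–Rogawski [JLR]. Matringe, Offen and Yang used such relations on a doubled group to prove local-global principles for linear and Galois periods [MOY]. In their setting the period of interest appears on the closed orbit, while here it appears on the open orbits. The positivity of integrals of tempered matrix coefficients is due to Sakellaridis and Venkatesh [SV, §6.2].

### 1.5. Notation

- The field $F$ is local in §2 and §3. Over an archimedean field, representations are Casselman–Wallach, tensor products are completed and linear forms are continuous.
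- $G=G_{2n}$, with standard maximal compact subgroup $K$.
- $P=MU$ is the standard parabolic subgroup of type $(n,n)$, and $u(Y)=\left(\begin{smallmatrix}I&Y\\0&I\end{smallmatrix}\right)$.
- $w=\left(\begin{smallmatrix}0&I\\I&0\end{smallmatrix}\right)$ and $H=O_w\subset G$. Note that $w\in H$.
- For a subgroup $Q$ of $G$ we put $Q_H=Q\cap H$. Then $H=P_HK_H$. The group $U_H$ consists of the $u(Y)$ with $Y$ alternating, and $M_H$ of the elements $m(g)=\mathrm{diag}(g,{}^tg^{-1})$.
- The modulus characters satisfy
$$\delta_P^{1/2}(m(g))=|\det g|^{n},\qquad \delta_{P_H}(m(g))=|\det g|^{n-1}.\tag{1.1}$$
- $\iota$ is the map that exchanges the two factors of a tensor square.
- The letter $c$ denotes a positive constant depending on normalizations. It may change from line to line.

## 2. An identity of invariant functionals

### 2.1

Let $\pi$ be almost tempered. Let $\lambda\in\mathbb R^n$ be the vector in which each $s_i$ is repeated according to the size of $\delta_i$, and let $\Xi_\lambda$ be the corresponding elementary spherical function. By [CHH], and [Su] for smooth vectors in the archimedean case,
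$$|\langle\pi(g)x,\tilde x\rangle|\ll\Xi_\lambda(g).\tag{2.1}$$
The implied constant is bounded by a continuous seminorm of $x\otimes\tilde x$. Let $B$ be the upper triangular Borel subgroup. There is $\theta<\frac12$ such that, for diagonal $a$ with $|a_1|\le\dots\le|a_n|$,
$$\Xi_\lambda(a)\ll\delta_B(a)^{1/2}\prod_i\max(|a_i|,|a_i|^{-1})^{\theta}.\tag{2.2}$$

**Lemma 2.1.**

1. *The function $\Xi_\lambda$ is integrable over $O_S$.*
2. *Let $F$ be $p$-adic and let $\Phi$ be a positive definite matrix coefficient of an irreducible tempered representation. Then $\int_{O_S}\Phi\ge0$.*

*Proof.* Use the Cartan decomposition of $O_S$. In a Witt basis its torus elements are
$$a=\mathrm{diag}(t_1,\dots,t_r,1,\dots,1,t_r^{-1},\dots,t_1^{-1}),\qquad |t_1|\le\dots\le|t_r|\le1.$$
The volume factor is $\ll\prod|t_i|^{2i-n}$, while $\delta_B(a)^{1/2}=\prod|t_i|^{n+1-2i}$. By (2.2) the integrand is $\ll\prod|t_i|^{1-2\theta}$. This proves (1).

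For (2), let $\Phi$ be bi-invariant under a compact open subgroup $K_0$. By temperedness it is a pointwise limit of finite sums $\sum f_i*f_i^*$, with $f_i\in C_c(K_0\backslash G_n)$ and $\sum\|f_i\|_2^2$ bounded. These sums are bounded by a fixed multiple of $\Xi_0$ [CHH]. Moreover,
$$\int_{O_S}f*f^*(h)\,dh=\int_{O_S\backslash G_n}\Big|\int_{O_S}f(hg)\,dh\Big|^2dg\ge0 .$$
Now apply dominated convergence. ∎

### 2.2

We recall the orbits of an orthogonal group on a Grassmannian. The description is valid over any field of characteristic $0$.

Let $V=F^n$ with the form $S$, let $n=n_1+n_2$, and let $P'$ be the standard parabolic subgroup of type $(n_1,n_2)$. We identify $P'g$ with the subspace $W=g^{-1}\langle e_1,\dots,e_{n_1}\rangle$. By Witt's theorem, the $O_S$-orbit of $W$ is determined by the isometry class of $W$.

Let $R$ be the radical of $W$ and $r=\dim R$. Write
$$V=R\oplus W_1\oplus W_2\oplus R',\qquad W=R\oplus W_1,\qquad W^\perp=R\oplus W_2,$$
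with $R'$ isotropic and orthogonal to $W_1\oplus W_2$. The stabilizer of $W$ is
$$O_{S,W}=\big(\mathrm{GL}(R)\times O(W_1)\times O(W_2)\big)\ltimes N_R,$$
where $N_R$ is the unipotent radical of the stabilizer of $R$. The image of $N_R$ in $\mathrm{GL}(W)\times\mathrm{GL}(V/W)$ is the unipotent radical of the parabolic subgroup that stabilizes $R$ and $R^\perp/W$. The conormal space of the orbit is $\mathrm{Sym}^2R$. In particular, over a local field the orbit is open exactly when $r=0$.

**Lemma 2.2.** *Let $\pi_1,\pi_2$ be almost tempered. Then $\alpha_S\ne0$ for $\pi_1\times\pi_2$ if and only if $S$ is congruent to some $S_1\oplus S_2$ with $\alpha_{S_i}\neq0$ for $\pi_i$, $i=1,2$.*

*Proof.* The open orbits are finite in number and their complement has measure zero. Choose representatives $\eta$ with $\eta O_S\eta^{-1}=O_{S_1\oplus S_2}$. The stabilizer $O_\eta$ of $P'\eta$ is then conjugate by $\eta$ to $O_{S_1}\times O_{S_2}$. Writing the pairing of induced representations as an integral over the open orbits gives, for suitable measures,
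$$\alpha_S(\varphi\otimes\tilde\varphi)=\sum_\eta\iint_{(O_\eta\backslash O_S)^2}(\alpha_{S_1}\otimes\alpha_{S_2})\big(\varphi(\eta h_1)\otimes\tilde\varphi(\eta h_2)\big)\,dh_1\,dh_2 .$$
Fubini's theorem applies by Lemma 2.1, since (2.1) for $\pi_1$ and $\pi_2$ gives
$$\int_{P'\backslash G_n}|\langle\varphi(xg),\tilde\varphi(x)\rangle|\,dx\ll\Xi_\lambda(g).$$
The formula proves one implication. For the other, take $\varphi$ and $\tilde\varphi$ supported near $P'\eta$. ∎

### 2.3

**Lemma 2.3.** *An almost tempered representation with a non-zero $O_S$-invariant linear form is even.*

*Proof.* For essentially square-integrable representations this holds because $-I\in O_S$. Otherwise write $\pi=\pi_1\times\pi_2$. We claim that no orbit with $r>0$ contributes to the space of invariant forms. Granting this, the given form is non-zero on the sections supported on some open orbit. Then $\pi_1\otimes\pi_2$ has an $O_{S_1}\times O_{S_2}$-invariant form, and we conclude by induction.

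By Bruhat theory and Frobenius reciprocity, a contribution from the orbit of $W$ gives a non-zero element of
$$\mathrm{Hom}_{O_{S,W}}\big(\delta_{P'}^{1/2}(\pi_1\otimes\pi_2)\otimes\mathrm{Sym}^j(\mathcal N),\ \delta_{O_{S,W}}\big)$$
for some $j\ge0$. Here $\mathcal N$ is the complexified conormal space, and $j=0$ in the $p$-adic case. The group $N_R$ acts trivially on $\mathcal N$.

Let $a(t)$, $t>0$ in the archimedean case, act by $t$ on $R$, by $t^{-1}$ on $R'$ and trivially on $W_1\oplus W_2$. It acts on $\mathcal N$ by $t^2$. With $d=n-2r$ we have
$$\delta_{P'}^{1/2}(a(t))=|t|^{rd/2+r^2},\qquad\delta_{O_{S,W}}(a(t))=|t|^{rd+r(r-1)} .$$
Hence $a(t)$ has an eigencharacter on the $N_R$-coinvariants of $\pi_1\otimes\pi_2$ whose absolute value is $|t|^e$, with $e\le rd/2-r$.

On the other hand, these exponents are controlled by the decay of matrix coefficients ([C, §4] for $p$-adic fields, [HS] for archimedean ones). Applying (2.1) and (2.2) to $\pi_1$ and $\pi_2$ gives $e\ge rd/2-2r\theta$. This is a contradiction, since $r>0$ and $2\theta<1$. ∎

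### 2.4

The main local result is the following.

**Proposition 2.4.** *Let $\delta$ be a square-integrable representation of $G_n$ with $\delta(-I)=1$. Then $\alpha_S\ne0$ for some $S\in X_n$.*

The case $n=1$ is trivial. The only other archimedean case is $F=\mathbb R$ and $n=2$, with $\delta$ of even weight $k$. Take $S=\mathrm{diag}(1,-1)$. The diagonal matrix coefficient of a unit vector of weight $k$ vanishes on the elements of determinant $-1$. At $\pm\left(\begin{smallmatrix}\cosh t&\sinh t\\ \sinh t&\cosh t\end{smallmatrix}\right)$ it equals $(\cosh t)^{-k}$. So its integral over $O_S$ is positive. The $p$-adic case is proved in §3.

Admitting the proposition, we obtain Theorem 1.3. The implication (2)⇒(1) is clear and (1)⇒(3) is Lemma 2.3. Twisting by $\nu^s$ does not change $\alpha_S$, so (3)⇒(2) follows from Proposition 2.4 and Lemma 2.2.

### 2.5

Let $\pi$ be almost tempered and put $I(s)=\pi\nu^s\times\pi\nu^{-s}$. By restriction to $K$ we realize all the $I(s)$ on one space. The standard intertwining operator $I(s)\to I(-s)$ is
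$$M(s)\varphi(g)=\iota\int_U\varphi(wug)\,du .$$
At $s=\frac12$ the integral converges absolutely when paired with a smooth vector.

The representation $g\mapsto\pi({}^tg^{-1})$ is isomorphic to $\tilde\pi$. So $\pi\otimes\pi$ has a non-zero $M_H$-invariant linear form $\ell$, unique up to a scalar, and $\ell\circ\iota=\pm\ell$. Using this isomorphism we regard $\alpha_S$ as a form on $\pi\otimes\pi$:
$$\alpha_S(x)=\int_{O_S}\ell\big((\pi(h)\otimes1)x\big)\,dh .$$
By (1.1), the linear form
$$Z(\varphi)=\int_{K_H}\ell(\varphi(k))\,dk=\int_{P_H\backslash H}\ell(\varphi(h))\,dh$$
is $H$-invariant on $I(-\frac12)$. It is non-zero because $PH$ is closed in $G$.

For $S\in X_n$ let $\eta_S=wu(-S/2)$. The point $P\eta_S$ is the subspace $W=\{(Sy/2,y):y\in F^n\}$, whose Gram matrix is $S$. Thus $P\eta_SH$ is open. Let $H_S=O(W)\times O(W^\perp)$ be the stabilizer of $W$ in $H$.

**Proposition 2.5.** *If $\alpha_S\ne0$ for $\pi$, then there is $\varphi\in I(\frac12)$, supported in $P\eta_SH$, such that $Z(M(\frac12)\varphi)\ne0$.*

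*Proof.* Let $\varphi$ be supported in $P\eta_SH$. We first compute, and then justify the computation. Write $U=\{u(Y):Y={}^tY\}\times U_H$ and merge the integral over $U_H$ with the one over $P_H\backslash H$:
$$\pm Z(M(\tfrac12)\varphi)=\int_{P_H\backslash H}\int_U\ell(\varphi(wuh))\,du\,dh=c\int_{M_H\backslash H}\int_{Y={}^tY}\ell(\varphi(wu(Y)h))\,dY\,dh .\tag{2.3}$$
By the support condition, only the matrices $Y=-\frac12g^{-1}S\,{}^tg^{-1}$ with $g\in G_n$ contribute. For such $Y$ we have $dY=c|\det g|^{-n-1}dg$ and
$$\ell(\varphi(wu(Y)h))=|\det g|^{n+1}\ell(\varphi(\eta_Sm(g)h)).$$
The right-hand side of (2.3) is therefore a positive multiple of $\int_{\Delta\backslash H}\ell(\varphi(\eta_Sh))\,dh$, where $\Delta=\{m({}^tk^{-1}):k\in O_S\}$.

We have $H_S=O(W)\Delta$. Under conjugation by $\eta_S$, the group $O(W)$ acts on $\pi\otimes\pi$ through $O_S$ on the first factor. So (2.3) becomes
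$$\pm Z(M(\tfrac12)\varphi)=c\int_{H_S\backslash H}\alpha_S(\varphi(\eta_Sh))\,dh .\tag{2.4}$$
The right-hand side is non-zero for suitable $\varphi$ supported near $P\eta_S$.

The outer integrand in (2.4) has compact support. By Lemma 2.1, all the multiple integrals above converge absolutely, and they do so uniformly for the translates of $\varphi$ by a small neighborhood of the identity in $G$.

It remains to justify moving $\ell$ inside the integral defining $M(\frac12)$. Replace $\varphi$ by its convolution with a function $f\in C_c^\infty(G)$ supported in that neighborhood. The composition of $Z$ with the action of $f$ is a smooth vector in the contragredient of $I(-\frac12)$, so it may be moved inside the integral. Fubini's theorem then gives (2.4) for the convolved section. Letting $f$ run through an approximate identity completes the proof. ∎

## 3. Proof of Proposition 2.4

In this section $F$ is $p$-adic, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field of size $q$. We apply §2.5 to a unitary square-integrable $\pi=\delta$ with $\delta(-I)=1$. We assume that $\alpha_S=0$ for all $S\in X_n$, and derive a contradiction.

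### 3.1. The intertwining operator

Write $\tau=\delta\otimes\delta$, with its inner product $(\ ,\ )$. For real $s$,
$$(\varphi,\varphi')=\int_U(\varphi(wu),\varphi'(wu))\,du$$
is an invariant sesquilinear pairing between $I(s)$ and $I(-s)$. It is a constant multiple of the integral over $K$.

We use the following known facts [Ze, T]. For $0<s<\frac12$ the representation $I(s)$ is irreducible and unitarizable. The representation $I(\frac12)$ has length two. The kernel $\sigma$ of $M(\frac12)$ is irreducible and tempered, and $I(\frac12)/\sigma$ is not generic.

**Lemma 3.1.**

1. *The operator $M(s)^{-1}$ has a simple pole at $s=\frac12$.*
2. *For $0<s<\frac12$, the form $(\varphi,M(s)\varphi')$ on $I(s)$ is positive definite.*
3. *$\ell\circ\iota=\ell$.*

*Proof.* (1) The operator has a pole since $M(\frac12)$ is not injective. Its leading coefficient is a non-zero intertwining operator with image in $\sigma$, hence equal to $\sigma$.

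Let $\mathbb W_s$ be the Whittaker functional on $I(s)$ given by the Jacquet integral. It is entire in $s$ and non-zero for every $s$. Its value at $s=\frac12$ is non-zero on $\sigma$. So $M(s)^{-1}$ and $\mathbb W_s\circ M(s)^{-1}$ have poles of the same order. By [Sh],
$$\mathbb W_s\circ M(s)^{-1}=\pm\gamma(2s,\delta\times\tilde\delta,\psi)\,\mathbb W_{-s}.$$
This gamma factor has a simple pole at $s=\frac12$.

(2) The form is invariant, so it is a multiple of an inner product. It suffices to test one vector. Let $\bar u(Y)={}^tu({}^tY)$. Let $\varphi$ be supported in $P\bar U$, with $\varphi(\bar u(Y))=\mathbf 1(Y)\,x\otimes x$, where $x\neq0$ and $\mathbf 1$ is the characteristic function of $\mathrm{Mat}_n(\mathcal O)$. For invertible $Y$,
$$wu(Y)=\begin{pmatrix}-Y^{-1}&I\\0&Y\end{pmatrix}\bar u(Y^{-1}).$$
Computing the pairing on $\bar U$, we get
$$(M(s)\varphi,\varphi)=c\,\delta(-I)\int_{\mathrm{Mat}_n(\mathcal O)}|(\delta(Y)x,x)|^2|\det Y|^{2s-n}\,dY .$$
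This is positive because $\delta(-I)=1$. It is the only place in this section where that hypothesis is used.

(3) We follow [LO, §2.4]. Realize $\delta$ in its Whittaker model and put $jW(g)=\overline{W(w_0{}^tg^{-1})}$, where $w_0$ is the antidiagonal permutation matrix. Then $j$ is an antilinear involution of the model. By [B] we may take
$$\ell(W_1\otimes W_2)=\int W_1(p)\overline{jW_2(p)}\,dp,$$
the integral being over the mirabolic subgroup modulo the maximal unipotent subgroup. For $W\ne0$, both $\ell(W\otimes jW)$ and $\ell(jW\otimes W)$ are positive. ∎

### 3.2. A family of positive definite functions

Since $Z\ne0$, we can fix a $K_H$-invariant vector $v$ such that $x=v(e)$ satisfies $\ell(x)\neq0$. We regard $v$ as an element of $I(-s)$ for every $s$. For real $s\le\frac12$ close to $\frac12$ put
$$\varphi_s=(\tfrac12-s)M(s)^{-1}v\in I(s),\qquad\Phi_s(g)=(I(g,s)\varphi_s,v).$$
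By Lemma 3.1(1), these are defined and continuous at $s=\frac12$. The function $\Phi_s$ is bi-$K_H$-invariant, and
$$M(s)\varphi_s=(\tfrac12-s)v.\tag{3.1}$$

By Lemma 3.1(2), $\Phi_s$ is positive definite for $s<\frac12$, and hence also for $s=\frac12$. By (3.1), $\varphi_{1/2}\in\sigma$. Thus $\Phi_{1/2}$ is a positive definite matrix coefficient of a tempered representation, and Lemma 2.1 gives
$$\int_H\Phi_{1/2}(h)\,dh\ge0.\tag{3.2}$$
On the other hand, our assumption and Lemma 2.2 give
$$\int_H\Phi_s(h)\,dh=0,\qquad s<\tfrac12.\tag{3.3}$$
We will show that the integral jumps downwards at $s=\frac12$.

### 3.3. Asymptotics

For integers $\mu_1\ge\dots\ge\mu_n\ge0$ let $t_\mu=\mathrm{diag}(\varpi^{\mu_1},\dots,\varpi^{\mu_n})$ and $a_\mu=m(t_\mu)$. Then $H$ is the disjoint union of the sets $K_Ha_\mu K_H$, and
$$\mathrm{vol}(K_Ha_\mu K_H)\ll q^{\sum_j(2n-2j)\mu_j}.$$
Let $z=m(\varpi I)$ and $K'=\mathrm{GL}_n(\mathcal O)$. From now on $\mu_n=0$, so that the double cosets are represented by the elements $z^ka_\mu$, $k\ge0$. For $k\ge1$, Macdonald's formula gives
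$$\mathrm{vol}(K_Hz^ka_\mu K_H)=c\,q^{n(n-1)k}\,|\det t_\mu|^{1-n}\,\mathrm{vol}(K't_\mu K').\tag{3.4}$$
Put $r(s)=q^{-n(1-2s)}$.

**Lemma 3.3.** *There is $\kappa<1$ such that, uniformly for $s\le\frac12$ close to $\frac12$,*
$$\int_{K_Hz^ka_\mu K_H}\Phi_s=\begin{cases}O(\kappa^{\mu_1})&k=0,\\ r(s)^kb_\mu(s)+O(\kappa^{k+\mu_1})&k\ge1,\end{cases}$$
*where*
$$b_\mu(s)=c\,(\tfrac12-s)\,\mathrm{vol}(K't_\mu K')\,|\det t_\mu|^{1-2s}\,(\iota\tau(a_\mu)x,x).$$

*Proof.* Choose a principal congruence subgroup $K_0$ that fixes $v$, and hence $\varphi_s$. Let $e_0$ be the projection onto the $K_0$-invariant vectors. Let $z_i$ be the element $a_\mu$ for $\mu=(1^i,0^{n-i})$, so that $z_n=z$. On the finite-dimensional space of $K_0$-invariants define
$$T_i(s)=q^{\sum_{j\le i}(2n-2j)}\,e_0I(z_i,s)e_0 .$$
The $z_i$ are dominant for a common Borel subgroup of $G$ contained in $P$. By [C, §4.1] the $T_i(s)$ commute, and
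$$q^{n(n-1)k+\sum_j(2n-2j)\mu_j}\,\Phi_s(z^ka_\mu)=\Big(T_n(s)^k\prod_{i<n}T_i(s)^{\mu_i-\mu_{i+1}}\varphi_s,\ v\Big).\tag{3.5}$$

By the same reference, the part of $T_i(s)$ with non-zero eigenvalues is isomorphic to $q^{-i}$ times the action of $z_i$ on the $K_0$-level vectors of a normalized Jacquet module of $I(s)$. The relevant parabolic subgroup has type $(i,2n-2i,i)$.

By the geometric lemma, the subquotients of this Jacquet module are obtained by cutting each of the two copies of $\delta$ into three pieces. By Casselman's criterion, a proper non-empty first piece of $\delta$ has positive central exponent, and a proper non-empty last piece has negative central exponent. At $s=\frac12$ the eigenvalues of $z_i$ therefore have absolute value at most $q^i$. Equality holds only for $i=n$ and the subquotient $\delta\nu^{-s}\otimes\delta\nu^{s}$. That subquotient occurs once, and $z$ acts on it by the scalar $q^{2ns}$.

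Consequently there is $\kappa<1$ such that, uniformly for $s$ near $\frac12$,
$$T_i(s)^k=O(\kappa^k)\quad(i<n),\qquad T_n(s)^k=r(s)^k\Pi(s)+O(\kappa^k),$$
where $\Pi(s)$ is a spectral projection depending holomorphically on $s$. We may assume that $r(s)>\kappa$. Together with (3.4) and (3.5), this proves the stated expansion with some coefficients $b_\mu(s)$.

To identify them, divide by $r(s)^k$ and let $k\to\infty$. Langlands' lemma on the leading asymptotics of a standard module [BW, Ch. XI] gives
$$\lim_{k\to\infty}q^{(n^2-2ns)k}\,\Phi_s(z^ka_\mu)=\Big(\int_U\varphi_s(wua_\mu)\,du,\ v(w)\Big).$$
We have $v(w)=x$ because $w\in K_H$. By (3.1) and (1.1), the right-hand side equals
$$(\tfrac12-s)\,(\iota\,v(a_\mu),x)=(\tfrac12-s)\,|\det t_\mu|^{n-2s}\,(\iota\tau(a_\mu)x,x).$$
Multiplying by (3.4) gives the formula for $b_\mu(s)$. ∎

### 3.4. Conclusion

Let $E(s)$ be the sum, over all $k$ and $\mu$, of the $O$-terms in Lemma 3.3. The series converges uniformly, so $E$ is continuous at $\frac12$. Since $b_\mu(\frac12)=0$, we have $E(\frac12)=\int_H\Phi_{1/2}$. For $s<\frac12$, the relation (3.3) reads
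$$0=E(s)+\frac{r(s)}{1-r(s)}\sum_\mu b_\mu(s).\tag{3.6}$$

The vector $x$ is $m(K')$-invariant, and the sets $K't_\mu K'$ form a fundamental domain for $G_n/\varpi^{\mathbb Z}$. The restriction of $\tau$ to $M_H$ is $\delta\otimes\bar\delta$. Since $\delta$ is square-integrable and $|\det t_\mu|^{1-2s}\le1$, dominated convergence and the Schur orthogonality relations give
$$\lim_{s\to1/2}\frac{\sum_\mu b_\mu(s)}{\frac12-s}=c\int_{G_n/\varpi^{\mathbb Z}}(\tau(m(g))x,\iota x)\,dg=c\,\ell(x)\overline{\ell(\iota x)}=c\,|\ell(x)|^2 .$$
The last equality is Lemma 3.1(3). Finally, $1-r(s)\sim2n\log q\cdot(\frac12-s)$. Passing to the limit in (3.6), we obtain
$$\int_H\Phi_{1/2}(h)\,dh=-c\,|\ell(x)|^2<0 .$$
This contradicts (3.2). Proposition 2.4 is proved, and with it Theorem 1.3.

## 4. Completion of proof

### 4.1

Now let $F$ be a number field and $\pi$ a unitary cuspidal representation of $\mathrm{GL}_n(\mathbb A)$. We use the notation of §1.5 for the corresponding algebraic groups, and write $[Q]=Q(F)\backslash Q(\mathbb A)$.

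The period $\mathcal P_S$ converges because cusp forms decrease rapidly. If it is non-zero, then every $\pi_v$ has a non-zero $O_S(F_v)$-invariant form. So the implication (1)⇒(2) of Theorem 1.2 follows from Lemma 2.3.

Assume that all the $\pi_v$ are even, and let $\Sigma$ and the $S_v$ be as in the theorem. By Theorem 1.3 we may enlarge $\Sigma$. We arrange that it contains the archimedean places and the places where $\pi$ ramifies. Suppose, for a contradiction, that
$$\mathcal P_S\equiv0\text{ on }\pi\text{ for every }S\in X_n(F)\text{ congruent to }S_v\text{ at all }v\in\Sigma.\tag{4.1}$$

Let $I(s)$ be the global induced representation, realized in functions on $U(\mathbb A)M(F)\backslash G(\mathbb A)$. Put
$$\mathbf h(u\,\mathrm{diag}(g_1,g_2)k)=|\det g_1/\det g_2|,\qquad\varphi_s=\mathbf h^s\varphi .$$
We choose $\varphi=\otimes\varphi_v$ as follows. For $v\in\Sigma$, let $\varphi_v$ be given by Proposition 2.5 for $S_v$. For $v\notin\Sigma$, let $\varphi_v$ be the normalized spherical vector.

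For $\xi\in\pi\otimes\pi$ and a section $\varphi'$, put
$$\ell(\xi)=\int_{\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(\mathbb A)^1}\xi(g,{}^tg^{-1})\,dg,\qquad Z(\varphi')=\int_{K_H}\ell(\varphi'(k))\,dk .$$
By multiplicity one, $g\mapsto{}^tg^{-1}$ carries the space of $\pi$ to its complex conjugate. Hence $\ell\ne0$. By local uniqueness $\ell$ is a product of local forms, and then so is $Z$. The Gindikin–Karpelevich formula gives, for a suitable normalization,
$$Z(M(s)\varphi_s)=\frac{L^\Sigma(2s,\pi\times\tilde\pi)}{L^\Sigma(2s+1,\pi\times\tilde\pi)}\prod_{v\in\Sigma}Z_v(M_v(s)\varphi_{v,s}).$$
The quotient of $L$-functions has a simple pole at $s=\frac12$ [JS]. The local factors are holomorphic there, and non-zero by our choice of $\varphi_v$. Therefore
$$Z(M(s)\varphi_s)\text{ has a pole at }s=\tfrac12.\tag{4.2}$$

### 4.2

Let $E(\varphi,s)$ be the Eisenstein series attached to $\varphi$. It is meromorphic in $s$, with at most a simple pole at $s=\frac12$ [MW]. This remains true for smooth sections that are not $K$-finite [L].

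Let $\Lambda^T$ be Arthur's truncation operator at a large height $T$. It maps functions of uniform moderate growth continuously to rapidly decreasing functions on $G(F)\backslash G(\mathbb A)^1$ [A]. Since $H(\mathbb A)\subset G(\mathbb A)^1$, the function
$$\mathcal I(s)=\int_{[H]}\Lambda^TE(h,\varphi,s)\,dh$$
is meromorphic, with at most a simple pole at $s=\frac12$.

**Lemma 4.2.** *Under the assumption (4.1), and for $T$ sufficiently large,*
$$\mathcal I(s)=c\left(\frac{T^{\frac12+s}}{\frac12+s}\,Z(\varphi)+\frac{T^{\frac12-s}}{\frac12-s}\,Z(M(s)\varphi_s)\right).$$

*Proof.* It suffices to prove this for $\operatorname{Re}s$ large. By [A, §4],
$$\Lambda^TE(g,\varphi,s)=\sum_{\gamma\in P(F)\backslash G(F)}(\phi_1-\phi_2)(\gamma g),\qquad\phi_1=\mathbf 1_{\mathbf h\le T}\,\varphi_s,\quad\phi_2=\mathbf 1_{\mathbf h>T}\,M(s)\varphi_s .$$
As $\operatorname{Re}s$ grows, both $\phi_i$ decay faster than any prescribed power of the norm on $U(\mathbb A)M(F)\backslash G(\mathbb A)^1$. This follows from the cutoffs and the rapid decay of cusp forms on $M$. The sums $\sum_\gamma|\phi_i(\gamma g)|$ then decay faster than any prescribed power of the norm on $G(F)\backslash G(\mathbb A)^1$. So we may unfold:
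$$\mathcal I(s)=\sum_{\eta\in P(F)\backslash G(F)/H(F)}\ \int_{H_W(F)\backslash H(\mathbb A)}(\phi_1-\phi_2)(\eta h)\,dh .$$
Here $W\subset F^{2n}$ is the $n$-dimensional subspace attached to $\eta$ as in §2.2, and $H_W$ is its stabilizer. Let $r$ be the dimension of the radical $R$ of $W$. There are three cases.

*The case $0<r<n$.* The image of $N_R$ in $M$ is the unipotent radical of a proper parabolic subgroup. The inner integral over $[N_R]$ vanishes by cuspidality.

*The case $r=0$.* Let $S$ be a Gram matrix of $W$. We first bound the height on this orbit. Put $\xi=\eta^{-1}(e_1\wedge\dots\wedge e_n)$. Then $\mathbf h(\eta h)=\|h^{-1}\xi\|^{-2}$ for the standard adelic norm on $\wedge^nF^{2n}$.

The form $w$ induces an $H$-invariant quadratic form $Q$ on $\wedge^nF^{2n}$. As $W$ is non-degenerate, $Q(\xi)\in F^\times$. The product formula gives
$$1=|Q(h^{-1}\xi)|\le C\,\|h^{-1}\xi\|^2,$$
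with $C$ depending only on $n$ and $F$. If $T>C$, it follows that $\phi_2(\eta h)=0$ and $\phi_1(\eta h)=\varphi_s(\eta h)$ for all $h\in H(\mathbb A)$.

If $S$ is not congruent to $S_v$ for some $v\in\Sigma$, then $\varphi_s(\eta h)=0$ by the support of $\varphi_v$. Otherwise we integrate first over $[H_W]=[O(W)]\times[O(W^\perp)]$. The integral over $[O(W)]$ is the period $\mathcal P_S$ of an element of $\pi$, and it vanishes by (4.1).

*The case $r=n$.* The Lagrangian subspaces form one orbit, and we may take $\eta=e$. By the Iwasawa decomposition and (1.1), the contribution is
$$c\int_{K_H}\int_{[\mathrm{GL}_n]}(\phi_1-\phi_2)(m(g)k)\,|\det g|^{1-n}\,dg\,dk .$$
Since $\mathbf h(m(g))=|\det g|^2$, this equals
$$c\Big(Z(\varphi)\int_0^Ty^{\frac12+s}\,\frac{dy}y-Z(M(s)\varphi_s)\int_T^\infty y^{\frac12-s}\,\frac{dy}y\Big).$$
The lemma follows. ∎

By (4.2) and Lemma 4.2, the function $\mathcal I(s)$ has a double pole at $s=\frac12$. This is impossible, so (4.1) is false. The proof of Theorem 1.2 is complete.

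### 4.3. The space of quadratic forms

It remains to prove Corollary 1.3. Let $F$ be $p$-adic. The space $X_n$ is a finite union of orbits $O_S\backslash G_n$.

By Lemma 2.1, tempered matrix coefficients are integrable over each $O_S$. In this situation [SV, Theorem 6.2.1] states that the Plancherel decomposition of $L^2(O_S\backslash G_n)$ is given by the measure $\mu_{\mathrm{pl}}$ together with the non-negative hermitian forms $\alpha_S$. The multiplicity of $\pi$ is thus the rank of $\alpha_S$.

This rank is at most $\dim\mathrm{Hom}_{O_S}(\pi,\mathbb C)$, which is finite [De]. By Theorem 1.3, the sum of the ranks over all classes of $S$ is positive exactly when $\pi$ is even. ∎
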